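\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\bk}{\mathbf k}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{The sharp threshold for spanning tree universality in randomly perturbed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
B\"ottcher, Han, Kohayakawa, Montgomery, Parczyk and Person proved that, for fixed $\alpha$ and $\Delta$, the union of an $n$-vertex graph of minimum degree $\alpha n$ with $G(n,D/n)$ asymptotically almost surely contains every spanning tree of maximum degree at most $\Delta$, for some $D=D(\alpha,\Delta)$. We show that $D=\log(1/\alpha)+O_\Delta(\log\log(3/\alpha))$ suffices, for every $\alpha=\alpha(n)$. As $\alpha\to0$, the first term is optimal and the second has the correct order. In particular, $(\log n)/n$ is a sharp threshold for $G(n,p)$ itself to contain all bounded degree spanning trees. The proof also shows that random regular graphs of large constant degree contain all such trees.
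\end{abstract}

\maketitle

\section{Introduction}

There are two classical ways of forcing a graph to have a given spanning subgraph. One is a minimum degree condition, as in Dirac's theorem~\cite{Dirac} on Hamilton cycles. The other is randomness: the binomial random graph $G(n,p)$ is asymptotically almost surely (a.a.s.) Hamiltonian once $np-\log n-\log\log n\to\infty$ \cite{KS}. Bohman, Frieze and Martin~\cite{BFM} combined the two in the \emph{randomly perturbed graph} $G_\alpha\cup G(n,p)$, where $G_\alpha$ is any $n$-vertex graph of minimum degree at least $\alpha n$. They showed that, for fixed $\alpha>0$, some $p=O(1/n)$ already gives Hamiltonicity.

Our subject is spanning trees. Let $\cT(n,\Delta)$ be the family of $n$-vertex trees of maximum degree at most $\Delta$. A graph is \emph{$\cT(n,\Delta)$-universal} if it contains all of them. Montgomery~\cite{Mon} proved that $G(n,C\log n/n)$ is a.a.s.\ $\cT(n,\Delta)$-universal for some $C=C(\Delta)$, and Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} recently showed that $C$ can be taken to be a large absolute constant. To our knowledge, the optimal constant $1+o(1)$ was known only for special classes, such as trees with linearly many leaves or with a bare path of linear length~\cite{HKS}.

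In the perturbed model, Krivelevich, Kwan and Sudakov~\cite{KKS} showed that $G_\alpha\cup G(n,D/n)$ a.a.s.\ contains any one tree from $\cT(n,\Delta)$, for some $D=D(\alpha,\Delta)$. B\"ottcher, Han, Kohayakawa, Montgomery, Parczyk and Person~\cite{BHKMPP} strengthened this to universality, and their proof gives $D=O_\Delta(\alpha^{-2\Delta-4})$. Hahn-Klimroth, Maesaka, Mogge, Mohr and Parczyk~\cite{HMMMP} allowed $\alpha$ to tend to zero. For a single tree they obtained $D=O_\Delta(\alpha^{-\Delta-1}\log(1/\alpha))$, and they reduced a bound of order $\log(1/\alpha)$ to an open question on almost spanning trees. For Hamilton cycles and $\alpha=o(1)$, Ma and Yan~\cite{MY} proved that $D=(1+o(1))\log(1/\alpha)$ suffices. We show that this many random edges give all bounded degree spanning trees at once, with no restriction on $\alpha$.

\begin{thm}\label{thm:main}
For every $\Delta\ge2$ there is $C=C(\Delta)$ such that the following holds for every $\alpha=\alpha(n)\in(0,1)$. If $G_\alpha$ is an $n$-vertex graph with $\delta(G_\alpha)\ge\lfloor\alpha n\rfloor$ and
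\[
np\ge\log(1/\alpha)+C\log\log(3/\alpha),
\]
then $G_\alpha\cup G(n,p)$ is a.a.s.\ $\cT(n,\Delta)$-universal.
\end{thm}

For $\alpha=1/(2n)$ the graph $G_\alpha$ may be empty, which gives the sharp threshold in $G(n,p)$.

\begin{cor}\label{cor:gnp}
For every $\Delta\ge2$ there is $C$ such that $G(n,p)$ is a.a.s.\ $\cT(n,\Delta)$-universal whenever $np\ge\log n+C\log\log n$.
\end{cor}

Theorem~\ref{thm:main} is optimal up to the value of $C$, by the usual bipartite example. Suppose that $\alpha\to0$ and $\alpha n\ge1$, and let $G_\alpha$ be complete bipartite with classes $A$ and $B$, where $|A|=\lfloor\alpha n\rfloor$. If $G_\alpha\cup G(n,p)$ has a Hamilton path, then at most $2|A|+2$ vertices have degree at most one in $G(n,p)[B]$. But if $np=\log(1/\alpha)+\log\log(1/\alpha)-\omega$, with $\omega\to\infty$ slowly, then by Chebyshev's inequality there are a.a.s.\ $(1+o(1))e^{\omega}\alpha n$ such vertices.

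We deduce Theorem~\ref{thm:main} from a technical result, Theorem~\ref{thm:tech}, which says that a certain random graph of \emph{bounded} degree is $\cT(n,\Delta)$-universal. Its proof uses neither absorption nor the usual distinction between trees with many leaves and trees with many bare paths. It is a second moment argument, related to the small subgraph conditioning method of Robinson and Wormald~\cite{RW} (see also Janson~\cite{Jan}), in which a dimension count takes the place of a union bound over trees.

The results of \cite{KKS,BHKMPP} have also been extended in other directions. Joos and Kim~\cite{JK} treated single trees of unbounded degree for fixed $\alpha$, and Han, Hu, Ping, Wang, Wang and Yang~\cite{HHPWWY} proved universality for dense graphs without large bipartite holes.

\section{Notation, main technical result, and proof overview}

Logarithms are natural, $(x)_k=x(x-1)\cdots(x-k+1)$, and $n$ is always large. The \emph{directed configuration model} $\vec C(n,k)$ is obtained by giving each vertex of $[n]$ a set of $k$ \emph{out-points} and a set of $k$ \emph{in-points}, choosing a uniformly random bijection from all out-points to all in-points, and turning each matched pair into an arc. Thus $\vec C(n,1)$ is a random permutation. We call a directed multigraph universal if its underlying simple graph is.

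\begin{thm}[Main technical result]\label{thm:tech}
For every $\Delta\ge2$ there is $K\ge6$ such that the union of $\Delta$ copies of $\vec C(n,1)$ and $\Delta$ copies of $\vec C(n,K-1)$, all independent, is a.a.s.\ $\cT(n,\Delta)$-universal.
\end{thm}

Until the end of Section~\ref{sec:tech} we fix $q=\Delta$. The letter $T$ ranges over $\cT(n,\Delta)$, and all estimates are uniform in $T$.

An \emph{arc} is a triple $(x,y,j)$ with tail $x\in[n]$, head $y\in[n]$ and colour $j\in[q]$. A \emph{pattern} is a set $J$ of arcs in which no two arcs of the same colour have the same tail or the same head. We write $J_j$ for its arcs of colour $j$, $V(J)$ for the set of vertices it covers, and $v(J)=|V(J)|$. Components, cycles and forests refer to the underlying multigraph, so loops and pairs of parallel arcs are cycles. Isomorphisms preserve colours and directions.

We regard $\Gamma=(\pi_1,\dots,\pi_q)\in S_n^q$ as the pattern of all arcs $(x,\pi_j(x),j)$. Let $\nu$ be the uniform measure on $S_n^q$. Inner products and norms are those of $L^2(\nu)$. For a pattern $F$, let $\Gamma_F$ be a uniformly random element of $S_n^q$ containing $F$.

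For each $T$ we fix a copy on $[n]$, an orientation, and a proper edge colouring with $q$ colours. By exchanging colours along alternating paths we can make the colour classes differ in size by at most one. So we may assume that colour $j$ is used $n-f_j$ times, where $f_j$ does not depend on $T$. Since the colour classes are matchings, $T$ is a pattern and $f_j\ge n/2$. Let $\varphi$ be a uniformly random permutation of $[n]$, independent of $\Gamma_T$. We let $\mu_T$ be the density of $\varphi(\Gamma_T)$ with respect to $\nu$, and we put
\[
p_T(J)=\Pr\bigl(J\subseteq\varphi(\Gamma_T)\bigr).
\]
Note that $p_T(J)$ depends only on the isomorphism type of $J$, and that $\Gamma$ contains a copy of $T$ whenever $\mu_T(\Gamma)>0$.

\subsection{Proof overview}
The $q$ permutations in Theorem~\ref{thm:tech} form a uniformly random $\Gamma\in S_n^q$ hidden inside the whole graph $G$. It is enough to show that a.a.s.\ $\EE[\mu_T(\Gamma)\mid G]>0$ for all $T$.

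We split $\mu_T$ into \emph{levels}, where level $r$ records the correlations between $r$ arcs. Although there are exponentially many trees, their level $r$ parts span a space of dimension $e^{O(r)}$ (Lemma~\ref{lem:dim}). Each of these parts has norm $e^{O(r)}$, and conditioning on $G$ multiplies the norm by roughly $K^{-r/2}$ (Lemma~\ref{lem:damp}). For large $K$, therefore, level $r\ge1$ is typically small for all trees simultaneously. The bound on the norms is the heart of the matter. It comes from Lemma~\ref{lem:two}, which we prove by deleting the arcs of $T$ one at a time.

This gives universality with probability close to one. To make the probability tend to one for fixed $K$, we express the low levels through the numbers of short cycles in $G$. Finally, in Section~\ref{sec:pert}, we couple a copy of $G$ into $G_\alpha\cup G(n,p)$. The graph $G_\alpha$ is needed only at the vertices of very low degree in $G(n,p)$.

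\section{Auxiliary lemmas}

\subsection{Randomly placed trees}

\begin{lem}\label{lem:spread}
\begin{enumerate}
\item[(a)] If $I$ and $J$ are vertex-disjoint patterns with $v(I)+v(J)\le n/4$, then $p_T(I\cup J)\le(32/n)^{|J|}p_T(I)$.
\item[(b)] If $J$ is the union of vertex-disjoint cycles $J^1,\dots,J^k$ and $|J|=O(1)$, then $n^{|J|}p_T(J)=\prod_i n^{|J^i|}p_T(J^i)+O(1/n)$.
\item[(c)] $\mu_T\le e^n$ everywhere, and so $\|\mu_T\|^2\le e^n$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\psi=\varphi^{-1}$. For (a), condition on $\psi|_{V(I)}$ and on the event $\psi(I)\subseteq\Gamma_T$. Then $\psi|_{V(J)}$ is uniform among at least $(n/2)^{v(J)}$ injections and independent of $\Gamma_T$. For $J^0\subseteq J$, at most $n^{v(J)-|J^0|}$ injections map $J^0$ into $T$. Indeed, $J^0$ must be a forest, and the image of one vertex in each component of $(V(J),J^0)$ determines the rest. If $J^0$ is the set of all arcs of $J$ mapped into $T$, then the images of the other arcs lie in $\Gamma_T$ with probability at most $(4/n)^{|J\setminus J^0|}$, because $f_j-|I_j|-|J_j|\ge n/4$. Summing over $J^0$ and using $v(J)\le2|J|$ gives (a).

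For (b), let $a(J^0,J)$ count the injections $V(J)\to[n]$ that map $J^0$ into $T$, and map each other arc of $J$ to an arc that shares neither its tail nor its head with an arc of $T$ of the same colour. Then
\[
p_T(J)=\sum_{J^0\subseteq J}\frac{a(J^0,J)}{(n)_{v(J)}\prod_j(f_j)_{|J_j\setminus J^0|}} .
\]
Here $v(J)=|J|$ and $a(J^0,J)\le n^{|J\setminus J^0|}$. Moreover, $a(J^0,J)$ differs from $\prod_i a(J^0\cap J^i,J^i)$ by $O(n^{|J\setminus J^0|-1})$, since a collision between two cycles costs one free choice. This gives (b).

Finally, any $\Gamma$ contains $\varphi(T)$ for at most $n$ choices of $\varphi$. Hence $\mu_T(\Gamma)\le(n/n!)\prod_j(n)_{n-f_j}\le n^n/n!\le e^n$.
\end{proof}

\subsection{Levels}
We use basic representation theory of the symmetric group~\cite{Sagan}. The description of levels in Lemma~\ref{lem:levels}(c) is well known; compare~\cite{EFP}.

Write $L^2(S_n)=\bigoplus_\rho U_\rho$ for the isotypic decomposition, indexed by the partitions $\rho$ of $n$. The \emph{level} of $\rho$ is $n-\rho_1$. Let $\Pi_r$ be the orthogonal projection of $L^2(\nu)$ onto the sum of those products $U_{\rho^1}\otimes\dots\otimes U_{\rho^q}$ whose $q$ levels add up to $r$. Put $\Pi_{\le r}=\Pi_0+\dots+\Pi_r$.

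Let $\cA_i$ be the operator on $L^2(S_n)$ that averages, over all $i$-sets $S\subseteq[n]$, the conditional expectation given $\pi|_S$. If $|\pi\cap\pi'|$ is the number of points at which $\pi$ and $\pi'$ agree, then
\begin{equation}\label{eq:kernel}
(\cA_if)(\pi)=\EE_{\pi'}\bigl[(|\pi\cap\pi'|)_i\,f(\pi')\bigr].
\end{equation}

\begin{lem}\label{lem:levels}
Let $\rho$ have level $r$.
\begin{enumerate}
\item[(a)] $\cA_i$ acts on $U_\rho$ as a scalar $e_i(\rho)\in[0,1]$, which is non-decreasing in $i$ and is positive if and only if $i\ge r$.
\item[(b)] If $r\le i\le m\le n/2$, then $e_i(\rho)=e_m(\rho)\binom ir/\binom mr$ and $e_m(\rho)\ge\binom mr/\binom nr$.
\item[(c)] The range of $\Pi_{\le r}$ is spanned by the functions $\one[J\subseteq\Gamma]$ with $|J|\le r$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:kernel}, $\cA_i$ is convolution with the character of the action of $S_n$ on ordered $i$-tuples of distinct points. So $e_i(\rho)$ is the multiplicity of $\rho$ in this representation divided by the dimension $d_\rho$. By Young's rule, this is the proportion of standard tableaux of shape $\rho$ that have $1,\dots,n-i$ in the first row. This gives (a).

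Let $\bar\rho$ be $\rho$ without its first row. If $r\le i\le n/2$, then $\rho_2\le n-i$, so there are exactly $\binom ird_{\bar\rho}$ such tableaux. Together with $d_\rho\le\binom nrd_{\bar\rho}$, this gives (b).

Finally, $\cA_{i_1}\otimes\dots\otimes\cA_{i_q}$ is an average of orthogonal projections. Its range is therefore the sum of their ranges, which is spanned by the functions $\one[J\subseteq\Gamma]$ with $|J_j|=i_j$ for all $j$. Now (c) follows from (a).
\end{proof}

\begin{lem}\label{lem:dim}
For $r\ge1$, the functions $\Pi_r\mu_T$ span a space of dimension at most $(32q)^{2r}$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:levels}(c), $\Pi_r\mu_T$ is a fixed linear function of the vector $(p_T(J))_{|J|\le r}$. For an arc $a=(x,y,j)$, let $\chi_a=\one[a\in\varphi(T)]$ and
\[
\chi'_a=\Bigl(1-\sum_{y'}\chi_{(x,y',j)}\Bigr)\Bigl(1-\sum_{x'}\chi_{(x',y,j)}\Bigr).
\]
Then
\[
p_T(J)=\EE\sum_{J^0\subseteq J}\ \prod_j\frac1{(f_j)_{|J_j\setminus J^0|}}\prod_{a\in J^0}\chi_a\prod_{a\in J\setminus J^0}\chi'_a ,
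\]
where terms with a zero denominator are omitted. This is the expectation of a polynomial of degree at most $2r$ in the $\chi_a$, whose coefficients do not depend on $T$.

The expectation of $\prod_{a\in A}\chi_a$ vanishes unless $A$ is a pattern and a forest, and it depends only on $T$ and the isomorphism type of $A$. There are at most $8^k$ plane forests with $k$ edges and no isolated vertices, and each can be coloured and oriented in $(2q)^k$ ways. So the dimension is at most $\sum_{k\le2r}(16q)^k\le(32q)^{2r}$.
\end{proof}

We exploit small dimension as follows. If a family $\mathcal G$ of random variables spans a space of dimension $d$, then expanding in an orthonormal basis and applying the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:sup}
\EE\sup_{g\in\mathcal G}g^2\le d\,\sup_{g\in\mathcal G}\EE g^2 .
\end{equation}

\subsection{The overlap of two copies}
Set
\[
C_1=(200q)^2,\qquad\delta=\frac1{8qC_1},\qquad\eps=\frac{\delta}{700q},\qquad m=\lfloor\eps n\rfloor .
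\]
The next lemma is the key estimate. The exchange argument in its proof is in the spirit of cluster swapping in statistical mechanics (see, e.g.,~\cite{She}).

\begin{lem}\label{lem:two}
There is $C_0=C_0(q)$ such that $\langle\mu_T,\cA_m^{\otimes q}\mu_T\rangle\le C_0$ for all $T$.
\end{lem}

\begin{proof}
Fix $T$. Give a pattern $I$ the weight $w(I)=m^{|I|}p_T(I)$ if $|I_j|\le2m$ for all $j$, and $w(I)=0$ otherwise. For $\Gamma\in S_n^q$ and $F\subseteq T$, put
\[
\Xi(\Gamma)=\sum_{I\subseteq\Gamma}w(I)\qquad\text{and}\qquad Z(F)=\EE\,\Xi(\Gamma_F).
\]
By \eqref{eq:kernel},
\[
\Xi=\sum_{i_1,\dots,i_q\le2m}\Bigl(\prod_j\frac{m^{i_j}}{i_j!}\Bigr)(\cA_{i_1}\otimes\dots\otimes\cA_{i_q})\mu_T .
\]
Hence $Z(\emptyset)\le e^{qm}$. As $\Xi$ is invariant under relabelling, $Z(T)=\langle\mu_T,\Xi\rangle$. Lemma~\ref{lem:levels}(a) and the bound $\sum_{i=m}^{2m}m^i/i!\ge e^m/3$ give $Z(T)\ge(e^m/3)^q\langle\mu_T,\cA_m^{\otimes q}\mu_T\rangle$. It therefore suffices to prove that
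\begin{equation}\label{eq:hybrid}
Z(F-a)\ge(1-2C_1/n)Z(F)\qquad\text{whenever }a\in F\subseteq T,
\end{equation}
for then we may take $C_0=3^qe^{3C_1}$.

Given $\Gamma$, let $\mathbf I\subseteq\Gamma$ be random with $\Pr(\mathbf I=I)=w(I)/\Xi(\Gamma)$. We first show that
\begin{equation}\label{eq:sub}
\Pr(A\subseteq\mathbf I)\le\delta^{|A|}\qquad\text{for every non-empty }A\subseteq\Gamma .
\end{equation}
If $w(I)>0$, then $v(I)\le4qm\le n/4$. So if $J$ is a union of components of $I$, Lemma~\ref{lem:spread}(a) gives $w(I)\le(32\eps)^{|J|}w(I\setminus J)$. Thus a given $J$ is a union of components of $\mathbf I$ with probability at most $(32\eps)^{|J|}$. There are at most $\binom{4qk}{k}\le(4eq)^k$ sets $J$ of $k$ arcs with $A\subseteq J\subseteq\Gamma$ all of whose components meet $A$, because a search starting from $A$ finds $J$ after querying at most $4qk$ arcs. Hence the probability in \eqref{eq:sub} is at most $\sum_{k\ge|A|}(128eq\eps)^k\le\delta^{|A|}$.

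A word $g$ in the letters $j^{\pm1}$, $j\in[q]$, describes a walk in $\Gamma$ from any vertex $y$: the letter $j$ follows the arc of colour $j$ forwards, and $j^{-1}$ follows it backwards. We write $yg$ for the end of this walk. A word is \emph{reduced} if no letter is followed by its inverse. Two vertices $y,y'$ are \emph{$k$-separated} if the vertices $yg$ and $y'g$, over all reduced words $g$ of length at most $k$, are all distinct. To \emph{switch} two arcs $(x,y,j)$ and $(x',y',j)$ is to replace them by $(x,y',j)$ and $(x',y,j)$.

\begin{claim}
Let $\Gamma'$ be obtained from $\Gamma$ by switching $(x,y,j)$ and $(x',y',j)$. Then $\Xi(\Gamma')\ge\Xi(\Gamma)/2$. If $y,y'$ are $k$-separated in $\Gamma$, then $\Xi(\Gamma')\ge(1-(4q\delta)^k)\Xi(\Gamma)$.
\end{claim}

\begin{proof}[Proof of the Claim]
By \eqref{eq:sub}, $\mathbf I$ avoids both switched arcs with probability at least $1-2\delta$, which gives the first statement.

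For the second, we may assume $k\ge1$. All walks below are taken in $\Gamma$. For a pattern $I$, let $W(I)$ be the smallest set of reduced words not beginning with $j^{-1}$ that contains the empty word and has the following property. If $g\in W(I)$, the word $gs$ is reduced and does not begin with $j^{-1}$, and $I$ has an arc corresponding to the letter $s$ at $yg$ or at $y'g$, then $gs\in W(I)$.

Call $I\subseteq\Gamma$ \emph{good} if $W(I)$ has no word of length $k$. If $I$ is not good, then it contains one of at most $(2q)^k2^k$ sets of $k$ arcs, and these $k$ arcs are distinct by separation. So $\mathbf I$ is good with probability at least $1-(4q\delta)^k$.

For good $I$, let $\theta$ be the involution of $[n]$ that exchanges $yg$ and $y'g$ for every $g\in W(I)$. By separation it is well defined, and it fixes $x$ and $x'$. We check that $\theta(I)\subseteq\Gamma'$. If one of the two switched arcs lies in $I$, then $\theta$ maps it to one of the two new arcs. Any other arc of $I$ with an end moved by $\theta$ has both ends moved, by the definition of $W(I)$. It is mapped to the corresponding arc of $\Gamma$ on the other side, which meets neither $x$ nor $x'$ and so lies in $\Gamma'$. The remaining arcs of $I$ are fixed by $\theta$ and lie in $\Gamma'$.

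For $g\in W(I)$, the letters that $I$ has at $yg$ are those that $\theta(I)$ has at $y'g$, and vice versa. By induction on the length of words, $W(\theta(I))=W(I)$. So $I$ can be recovered from $\theta(I)$. Since $w(\theta(I))=w(I)$, the Claim follows.
\end{proof}

Now fix $a=(x,y,j)\in F\subseteq T$. Let $\Pr^*$ be the law of $\Gamma_F$ reweighted by $\Xi/Z(F)$. For any set $A$ of at most $n/4$ arcs outside $F$,
\begin{equation}\label{eq:tilt}
{\Pr}^*(A\subseteq\Gamma)\le(8/n)^{|A|}.
\end{equation}
Indeed, if $a'\in A\subseteq\Gamma$, then $a'$ can be switched with at least $n/4$ arcs outside $F\cup A$. Each result contains $F\cup(A-a')$, has at least half the weight of $\Gamma$, and determines $\Gamma$. So \eqref{eq:tilt} follows by induction.

We deduce that, for any vertex $z$ and any reduced word $g$ of length $\ell\ge1$,
\begin{equation}\label{eq:fix}
{\Pr}^*(zg=z)\le32^\ell/n .
\end{equation}
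We may assume $\ell\le\log n$. Suppose that the walk first revisits a vertex at step $i\le\ell$. Its first $i$ arcs are distinct and end with a cycle, which contains an arc outside the forest $F$. Choose the set of steps that use arcs outside $F$, and let $h$ be its size. Each of these steps, except the last, has at most $n$ possible ends. The end of the last one is determined by the revisited vertex, for which there are at most $i$ choices. By \eqref{eq:tilt}, the probability is at most $\sum_{i\le\ell}i16^i/n\le32^\ell/n$, since each choice of steps contributes at most $in^{h-1}(8/n)^h$.

Let $y'$ be independent of $\Gamma_F$ and uniform among the at least $n/2$ vertices that are not heads of arcs of colour $j$ in $F-a$. If $y'\ne y$, switch $a$ with the arc of colour $j$ that has head $y'$; otherwise do nothing. The result is distributed as $\Gamma_{F-a}$.

For $y'\neq y$, let $k^*$ be the largest $k$ such that $y,y'$ are $k$-separated. If $k^*=k$, then some non-empty reduced word of length at most $2k+2$ fixes $y$, fixes $y'$, or takes $y$ to $y'$. By \eqref{eq:fix},
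\[
{\Pr}^*(y'\ne y,\ k^*=k)\le(2q+1)^{2k+2}\,\frac{2\cdot32^{2k+2}+2}{n}\le\frac{C_1^{k+1}}n .
\]
The Claim now gives $Z(F-a)/Z(F)\ge1-\sum_{k\ge0}(4q\delta)^kC_1^{k+1}/n=1-2C_1/n$, which is \eqref{eq:hybrid}.
\end{proof}

\subsection{Hiding permutations in a configuration}
Let $K\ge6$, and let $\sigma$ be a bijection of points as in $\vec C(n,K)$. A \emph{transversal} of $\sigma$ is a set of $n$ of its pairs that uses one out-point and one in-point at each vertex. It projects to a permutation of $[n]$. Let $\ell_\sigma(\pi)$ be $(Kn)_nK^{-2n}$ times the number of transversals projecting to $\pi$, so that $\ell_\sigma(\pi)$ has mean $1$ for uniform $\sigma$.

Let $G=(\sigma_1,\dots,\sigma_q)$ consist of one such bijection for each colour, and let $\PP$ be the uniform law of $G$. For $f\in L^2(\nu)$ put
\[
L_f(G)=\langle f,\ell_{\sigma_1}\otimes\dots\otimes\ell_{\sigma_q}\rangle,
\]
and write $L$ for $L_f$ with $f\equiv1$.

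A second law $\QQ$ is defined as follows. Choose $\Gamma$ according to $\nu$, lift its arcs to uniformly random points to obtain a tuple $\tau$, and match the remaining points of each colour uniformly to obtain $G$. Under $\QQ$, the graph $G$ is exactly that of Theorem~\ref{thm:tech}. It has density $L$ with respect to $\PP$, and given $G$ the tuple $\tau$ is uniform among all tuples of transversals. Hence
\begin{equation}\label{eq:post}
\EE_\QQ[f(\Gamma)\mid G]=L_f(G)/L(G).
\end{equation}

We now refine the second moment calculation for perfect matchings (compare~\cite{BM}). Fix $\pi$, $\pi'$ and $i$ of their common arcs. There are $K^{2n}(K-1)^{2(n-i)}$ compatible pairs of lifts that coincide on exactly these arcs, and each pair lies in $\sigma$ with probability $1/(Kn)_{2n-i}$. Therefore
\begin{equation}\label{eq:cov}
\EE\,\ell_\sigma(\pi)\ell_\sigma(\pi')=\sum_{i=0}^n\beta_i\,(|\pi\cap\pi'|)_i,\qquad
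\beta_i=\frac{(K-1)^{2(n-i)}\,(Kn)_n}{K^{2n}\,i!\,(Kn-n)_{n-i}},
\end{equation}
where the $i$th term accounts for the pairs of transversals with $i$ common elements.

With $s=(K-2)n+1$ and $x=(K-1)^{-2}$ we have $\beta_i=\beta_0\binom{s+i-1}ix^i$. Thus $\beta_i=\beta\Pr(\xi=i)$ for $i\le n$, where $\xi$ is a negative binomial variable and $\beta=\beta_0(1-x)^{-s}$. Stirling's formula gives $\beta\to(K-1)/\sqrt{K(K-2)}$, so $\beta\le2$. Also, for $r\le n$,
\begin{equation}\label{eq:nb}
\EE\binom\xi r=\binom{s+r-1}r\bigl(K(K-2)\bigr)^{-r}\le\frac{(2n/K)^r}{r!},
\end{equation}
and this moment is $(1+o(1))(n/K)^r/r!$ for fixed $r$. Taking $r=n$ shows that $\Pr(\xi>n)=o(1)$. In particular,
\begin{equation}\label{eq:L}
\EE_\PP L^2=\Bigl(\sum_i\beta_i\Bigr)^q=(1-o(1))\beta^q\le2^q .
\end{equation}

\begin{lem}\label{lem:damp}
Let $0<\zeta<1$. If $K$ is large enough in terms of $q$ and $\zeta$, then $\EE_\PP L_{\Pi_r\mu_T}^2\le\zeta^r$ for all $T$ and all $r\ge1$.
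\end{lem}

\begin{proof}
By \eqref{eq:kernel} and \eqref{eq:cov}, $\EE_\PP L_f^2=\langle f,\mathcal K^{\otimes q}f\rangle$, where $\mathcal K=\sum_i\beta_i\cA_i$. Put $\gamma=2en/(Km)\le4e/(\eps K)$, which we may assume is less than $1$.

Let $\rho$ have level $t$. If $t\le m$, then Lemma~\ref{lem:levels}, \eqref{eq:nb} and $(m)_t\ge(m/e)^t$ give
\[
\sum_{i\le m}\beta_ie_i(\rho)\le2e_m(\rho)\frac{(2n/K)^t}{(m)_t}\le2\gamma^te_m(\rho),
\]
while for $t>m$ this sum is zero. Also $\sum_{i>m}\beta_i\le2\,\EE\binom\xi m\le2\gamma^m$. So the eigenvalue of $\mathcal K$ on $U_\rho$ is at most $2\gamma^te_m(\rho)+2\gamma^m$.

Multiplying over the colours, and using Lemmas~\ref{lem:two} and~\ref{lem:spread}(c), we get
\[
\EE_\PP L_{\Pi_r\mu_T}^2\le2^q\gamma^r\langle\mu_T,\cA_m^{\otimes q}\mu_T\rangle+4^q\gamma^m\|\mu_T\|^2\le2^qC_0\gamma^r+4^q\gamma^me^n .
\]
We may assume $r\le qn$, and we have $m\ge\eps n/2$. So both terms are at most $\zeta^r/2$ when $\gamma$ is small enough.
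\end{proof}

\subsection{Short cycles}\label{sec:cycles}
In this subsection $r$ and $K$ are fixed, and implicit constants may depend on them. The letter $c$ ranges over the isomorphism types of patterns that are cycles of length $|c|\le r$. There are at most $(2q)^k$ types of length $k$.

Let $\lambda_c=1/|\mathrm{Aut}(c)|$. Let $X_c$ count the copies of $c$ in $\Gamma$, and let $Y_c$ count the sets of $|c|$ pairs of $G$ that project to a copy of $c$. The usual method of moments (as in \cite[Chapter~9]{JLR}) gives the following. Under $\nu$, the $X_c$ converge jointly, with all moments, to independent Poisson variables $X_c^\infty$ with means $\lambda_c$. Under $\PP$, the same holds for the $Y_c$, with means $\lambda_cK^{|c|}$. Moreover, a.a.s.\ no connected subgraph of $\Gamma$, or of $G$, with at most $4r$ arcs contains two cycles. We write $\cE$ for this last event in $\Gamma$.

For a vector $\bk=(k_c)$ of non-negative integers, put $\|\bk\|=\sum_ck_c|c|$ and $(X)_\bk=\prod_c(X_c)_{k_c}$. We only use vectors with $\|\bk\|\le r$. Let $N_\bk(\Gamma)$ count the ways to choose, for every $c$, an ordered list of $k_c$ copies of $c$, with all these cycles vertex-disjoint. Define $N_\bk(G)$ likewise. Then $N_\bk(\Gamma)\le(X)_\bk$, with equality on $\cE$.

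Put $d_c=d_c(T)=n^{|c|}p_T(c)-1$. By Lemma~\ref{lem:spread}(a), $|d_c|\le32^{|c|}$. For a power series $h(z)$, let $[h]_r$ be the sum of its coefficients of $z^0,\dots,z^r$. The binomial theorem gives coefficients $b_\bk(T)=O(1)$ such that, for all $x=(x_c)$,
\begin{equation}\label{eq:b}
\Bigl[\prod_c(1+d_cz^{|c|})^{x_c}\exp(-\lambda_cd_cz^{|c|})\Bigr]_r=\sum_{\bk}b_\bk(T)\,(x)_\bk .
\end{equation}
Let $H_T(\Gamma)=\sum_\bk b_\bk(T)N_\bk(\Gamma)$.

\begin{lem}\label{lem:low}
$\EE_\nu\sup_T|\Pi_{\le r}\mu_T-H_T|=o(1)$.
\end{lem}

\begin{proof}
Let $\mathcal V$ be the space of functions in the range of $\Pi_{\le r}$ that are invariant under relabelling. By Lemma~\ref{lem:levels}(c), it is spanned by the functions counting copies of a pattern with at most $r$ arcs. So it has bounded dimension and contains every $N_\bk$. The function $g_T=\Pi_{\le r}\mu_T-H_T$ lies in $\mathcal V$, and $\|g_T\|=O(1)$ by Lemmas~\ref{lem:levels}(b) and~\ref{lem:two}.

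First we show that $\langle g_T,N_\bk\rangle=o(1)$. By Lemma~\ref{lem:spread}(b),
\[
\langle\Pi_{\le r}\mu_T,N_\bk\rangle=\langle\mu_T,N_\bk\rangle=\prod_c\bigl(\lambda_c(1+d_c)\bigr)^{k_c}+o(1).
\]
If we put $x=X^\infty$ in the product in \eqref{eq:b}, multiply by $(X^\infty)_\bk$ and take expectations, we obtain $\prod_c(\lambda_c(1+d_cz^{|c|}))^{k_c}$. This is a polynomial in $z$ of degree at most $r$. So $\langle H_T,N_\bk\rangle$ also equals $\prod_c(\lambda_c(1+d_c))^{k_c}+o(1)$, as required.

Next we show that every $g\in\mathcal V$ agrees on $\cE$ with some $g^\circ=\sum_\bk u_\bk N_\bk$. By inclusion--exclusion, $g$ is a linear combination of products of homomorphism counts $\hom(J,\Gamma)$. Here each $J$ is a connected arc-coloured digraph, and the total number of arcs in each product is at most $r$. If $J$ has a homomorphism to a pattern that is a tree, then $\hom(J,\Gamma)=n$. Otherwise, on $\cE$, the image of every homomorphism contains exactly one cycle. The neighbourhood of radius $r$ of that cycle is determined by its type, and hence $\hom(J,\Gamma)$ is a fixed linear combination of the $X_c$ with $|c|\le|J|$. So on $\cE$ the function $g$ is a linear combination of the $(X)_\bk=N_\bk$.

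The Gram matrix of the functions $N_\bk\one_\cE$ converges to that of the $(X^\infty)_\bk$, which is positive definite. Hence $\max|u_\bk|=O(\|g\one_\cE\|)$. For $g=g_T$ the coefficients are therefore bounded, and
\[
\|g_T\one_\cE\|^2=\langle g_T,g_T^\circ\rangle-\langle g_T,g_T^\circ\one_{\cE^c}\rangle=o(1),
\]
since the $N_\bk$ have bounded fourth moments. So the coefficients are in fact $o(1)$, uniformly in $T$, and $\EE_\nu\sup_T|g_T|\one_\cE=o(1)$. Finally, $\EE_\nu\sup_Tg_T^2=O(1)$ by \eqref{eq:sup}, and thus $\EE_\nu\sup_T|g_T|\one_{\cE^c}=o(1)$.
\end{proof}

The last lemma says, roughly, that a short cycle of $G$ of length $k$ lies in $\Gamma$ with conditional probability $K^{-k}$.

\begin{lem}\label{lem:thin}
$\EE_\QQ\bigl|\EE_\QQ[N_\bk(\Gamma)\mid G]-K^{-\|\bk\|}N_\bk(G)\bigr|=o(1)$.
\end{lem}

\begin{proof}
Let $a=\|\bk\|$, and let $a_j$ be the number of arcs of colour $j$ in a collection of cycles counted by $N_\bk$. Call a set $A$ of pairs of points \emph{admissible} if it projects injectively to a pattern with $a_j$ arcs of each colour $j$. For $A\subseteq G$ put $D(A)=\QQ(A\subseteq\tau\mid G)-K^{-a}$. The difference in the lemma is the sum of $D(A)$ over the collections counted by $N_\bk(G)$, all of which are admissible.

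In each colour we may permute the tails, the heads, and the points at each vertex independently. These symmetries preserve $\PP$, $L$ and $D$, and they act transitively on admissible sets. So $u=\EE_\PP[L\,|D(A)|\mid A\subseteq G]$ is the same for all admissible $A$. The expectation in the lemma is at most $u\,\EE_\PP N_\bk(G)=O(u)$.

Let $\mathbf A$ consist of $a_j$ uniformly random pairs of $\sigma_j$ for each $j$. It is a.a.s.\ admissible, so $(1-o(1))u^2\le\EE_\PP[L^2D(\mathbf A)^2]$. Counting pairs of transversals by their intersection, as in \eqref{eq:cov}, and using \eqref{eq:nb}, we get
\[
\EE_\PP\bigl[L^2\,\QQ(\mathbf A\subseteq\tau\mid G)^2\bigr]=\prod_j\sum_i\beta_i\binom i{a_j}\Big/\binom{Kn}{a_j}\le(1+o(1))\beta^qK^{-2a}.
\]
Given $G$, the average of $\QQ(\mathbf A\subseteq\tau\mid G)$ over $\mathbf A$ is $\prod_j\binom n{a_j}/\binom{Kn}{a_j}=K^{-a}+o(1)$. Together with \eqref{eq:L}, this gives $\EE_\PP[L^2D(\mathbf A)^2]=o(1)$.
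\end{proof}

\section{Main technical result}\label{sec:tech}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Choose $K\ge128$ so large that Lemma~\ref{lem:damp} holds with $\zeta=(64q)^{-2}$ and
\begin{equation}\label{eq:K}
\sum_{k\ge1}(2q)^k\bigl((64/\sqrt K)^k+(64^2/K)^k\bigr)\le\tfrac12 .
\end{equation}
If $\EE_\QQ[\mu_T(\Gamma)\mid G]>0$, then $G$ contains some $\Gamma$ with $\mu_T(\Gamma)>0$, and hence a copy of $T$. Fix $\eta\in(0,1)$. We show that, with $\QQ$-probability at least $1-2\eta-o(1)$, this conditional expectation is positive for every $T$. Put $t=2^q/\eta^2$, and fix $r$ with $2^{-r}\le\eta e^{-2t}/4$.

We begin with the levels above $r$. By \eqref{eq:post}, \eqref{eq:sup} and Lemmas~\ref{lem:dim} and~\ref{lem:damp}, for every $s\ge1$,
\[
\EE_\QQ\sup_T\bigl|\EE_\QQ[\Pi_s\mu_T\mid G]\bigr|\le\EE_\PP\sup_T|L_{\Pi_s\mu_T}|\le\bigl((32q)^{2s}\zeta^s\bigr)^{1/2}=2^{-s}.
\]
By Markov's inequality, with $\QQ$-probability at least $1-\eta$,
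\begin{equation}\label{eq:high}
\sup_T\bigl|\EE_\QQ[\mu_T-\Pi_{\le r}\mu_T\mid G]\bigr|\le e^{-t}/4 .
\end{equation}

For the levels up to $r$ we use the notation of Section~\ref{sec:cycles}. By \eqref{eq:L}, events that hold a.a.s.\ under $\PP$ also hold a.a.s.\ under $\QQ$. So a.a.s.\ $N_\bk(G)=(Y)_\bk$ for all $\bk$. Lemmas~\ref{lem:low} and~\ref{lem:thin} now show that a.a.s., uniformly in $T$,
\begin{equation}\label{eq:low}
\EE_\QQ[\Pi_{\le r}\mu_T\mid G]=\sum_\bk b_\bk(T)K^{-\|\bk\|}(Y)_\bk+o(1)=[h_T]_r+o(1),
\end{equation}
where
\[
h_T(z)=\prod_c\bigl(1+d_c(z/K)^{|c|}\bigr)^{Y_c}\exp(-\lambda_cd_cz^{|c|}).
\]

For complex $z$ with $|z|\le2$, the numbers $y_c=d_c(z/K)^{|c|}$ satisfy $|y_c|\le(64/K)^{|c|}\le1/2$, and so $|\log(1+y_c)-y_c|\le|y_c|^2$. Hence $|\log h_T(z)|\le\Lambda$, where
\[
\Lambda=\sum_c\Bigl(\bigl|Y_c-\lambda_cK^{|c|}\bigr|(64/K)^{|c|}+Y_c(64/K)^{2|c|}\Bigr)
\]
does not depend on $T$. Under $\PP$, the mean and variance of $Y_c$ tend to $\lambda_cK^{|c|}\le K^{|c|}$. So $\EE_\PP\Lambda\le1$ by \eqref{eq:K}. By \eqref{eq:L} and the Cauchy--Schwarz inequality, $\QQ(\Lambda>t)\le(2^q/t)^{1/2}=\eta$.

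If $\Lambda\le t$, then $h_T(1)\ge e^{-t}$, and Cauchy's estimate bounds the $k$th Taylor coefficient of $h_T$ by $e^t2^{-k}$. Thus $[h_T]_r\ge e^{-t}-e^t2^{-r}\ge3e^{-t}/4$ for all $T$. Together with \eqref{eq:high} and \eqref{eq:low}, this gives $\EE_\QQ[\mu_T(\Gamma)\mid G]\ge e^{-t}/2-o(1)>0$ for all $T$. Since $K$ does not depend on $\eta$, the theorem follows.
\end{proof}

\section{Tree universality in randomly perturbed graphs}\label{sec:pert}

We first pass to a more convenient model. In the \emph{random $M$-out graph}, each vertex independently joins itself to a uniformly random set of $M$ other vertices. We use Walkup's theorem~\cite{Wal}: if each vertex in each of two disjoint $N$-sets independently chooses two distinct, uniformly random neighbours in the other set, then the resulting bipartite graph a.a.s.\ has a perfect matching.

\begin{prop}\label{prop:out}
For every $\Delta\ge2$ there is $M$ such that the random $M$-out graph is a.a.s.\ $\cT(n,\Delta)$-universal.
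\end{prop}

\begin{proof}
Take $K$ from Theorem~\ref{thm:tech}, and let $M=6\Delta K$. From the $M$-set chosen by a vertex $v$ we can generate $M$ independent uniform elements of $[n]$, each lying in that set or equal to $v$. In the $2\Delta$ configuration models of Theorem~\ref{thm:tech}, the vertex $v$ has $2\Delta K$ points in total. So each point can make three independent uniform choices among the points on the opposite side of its model.

A.a.s.\ every point chooses at least two distinct points. By Walkup's theorem, each of the $2\Delta$ bipartite graphs on points then a.a.s.\ has a perfect matching. Choose one uniformly at random in each. By symmetry, given that they exist, these matchings are independent uniform bijections. Apart from loops, their arcs are edges of the $M$-out graph, so Theorem~\ref{thm:tech} applies.
\end{proof}

The $M$-out graph is not contained in $G(n,p)$ when the latter has vertices of low degree. We shall give each such vertex a star, using $G_\alpha$ when necessary, and arrange that these stars play the part of stars that occur naturally in the $M$-out graph.

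\begin{proof}[Proof of Theorem~\ref{thm:main}]
By monotonicity we may assume $\alpha\ge1/(2n)$. Take $M$ from Proposition~\ref{prop:out}, and put $a=\log(3/\alpha)>1$. Let $G_1,G_2,G_3$ be independent copies of $G(n,d_i/n)$ on the vertex set $V$ of $G_\alpha$, where
\[
d_1=c_1(1+\log a),\qquad d_2=a+c_2(1+\log a),\qquad d_3=1,
\]
and $c_2$ and then $c_1$ are chosen large in terms of $M$. For large $C$ we have $d_1+d_2+d_3\le np$. So it suffices to show that $H=G_\alpha\cup G_1\cup G_2\cup G_3$ is a.a.s.\ universal. By symmetry, we may assume that $G_\alpha$ has been relabelled by an independent uniformly random permutation.

\smallskip\noindent\emph{Step 1: generating the $M$-out graph.}
Let $R$ be the random digraph on $[n]$ in which each of the $n(n-1)$ arcs appears independently with probability $1/(100n)$. Let $B$ be the set of vertices $x\le n/10$ of out-degree exactly $M$. Define a graph $O$ by letting each $x\in B$ choose its out-neighbours in $R$, and letting each $x\notin B$ choose a fresh uniformly random set of $M$ other vertices. Then $O$ is the random $M$-out graph.

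Let $R_0$ be the union of the components of the underlying simple graph of $R$ that contain a vertex $x\le n/10$. By Chebyshev's inequality, a.a.s.\ $R$ has at most $n/20$ arcs, so that $R_0$ has fewer than $n/4$ vertices. Similarly, for some $c_0=c_0(M)\in(0,1)$, a.a.s.\ at least $c_0n$ components of $R_0$ are stars formed by a vertex of $B$ and its $M$ out-neighbours.

The expected number of cycles in the underlying simple graph of $R$ is less than $1/2$. From now on we condition on this graph being a forest. The properties above, and the universality of $O$, still hold a.a.s.

\smallskip\noindent\emph{Step 2: the vertices of low degree.}
We may assume that $G_1$ contains the underlying graph of a random digraph with arc probability $d_1/(2n)$. Let $S$ be the set of vertices with out-degree less than $M$ in this digraph. For $v\notin S$, let $O_v$ be a uniformly random set of $M$ out-neighbours of $v$. Given $S$, the $O_v$ are independent uniform $M$-subsets of $V\setminus\{v\}$. We do not look at them until Step~4.

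Each vertex lies in $S$ independently, with probability at most $e^{-d_1/20}$. Since $d_2\le(1+c_2)a$, for large $c_1$ this is at most $c_0/(4(M+1)d_2)$. As $d_2=O(\log n)$, a.a.s.
\[
|S|\le c_0n\qquad\text{and}\qquad(M+1)|S|\le\frac n{2d_2}\le\frac n2 .
\]

We now find disjoint stars in $G_2\cup G_\alpha$, one centred at each vertex of $S$ and each with $M$ leaves outside $S$. Go through the vertices $v\in S$ in turn, and expose the edges of $G_2$ from $v$ to the unused vertices outside $S$. If there are at least $M$, use $M$ of them; otherwise call $v$ \emph{bad}. There are always at least $n-n/(2d_2)$ candidates. So, whatever the history, $v$ is bad with probability at most
\[
Md_2^Me^{1-d_2}\le M\bigl((1+c_2)a\bigr)^M\alpha\,(ea)^{-c_2}\le\frac\alpha{100Ma}.
\]
Therefore a.a.s.\ at most $\alpha n/(20M)$ vertices are bad. This follows from Markov's inequality if $\alpha\le n^{-1/2}$, and from Chernoff's inequality otherwise.

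If $\alpha n<20M$, there are then no bad vertices. Otherwise $\delta(G_\alpha)\ge\alpha n/2$. At least $n/2$ vertices outside $S$ are still unused, and $G_\alpha$ is labelled at random. So, by the hypergeometric tail bound, a given bad vertex has fewer than $\alpha n/8$ unused $G_\alpha$-neighbours outside $S$ with probability at most $e^{-\alpha n/32}$. The expected number of bad vertices for which this happens is at most $\alpha ne^{-\alpha n/32}/a$, which is $o(1)$ in both ranges of $\alpha$. As the bad vertices need at most $\alpha n/20$ leaves in total, we can a.a.s.\ choose their stars greedily in $G_\alpha$. Let $U$ be the set of vertices in none of the stars, so that $|U|\ge n/2$.

\smallskip\noindent\emph{Step 3: embedding $R_0$.}
Given $U$, we couple $R$ with $G_3$ so that a.a.s.\ $R_0$ embeds into $G_3[U]$. Explore $R_0$ breadth first, and map each new root to an arbitrary unused vertex of $U$.

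Suppose that fewer than $n/4$ vertices have been found and that we process a vertex $x$. Given the history, the unexposed edges of $R$ follow a product measure conditioned on a decreasing event. By Harris's inequality, $x$ has at least $k$ children with probability at most $\binom nk(50n)^{-k}\le50^{-k}/k!$. On the other hand, the pairs joining the image of $x$ to the unused vertices of $U$ have not been exposed in $G_3$, and there are at least $n/4$ of them. For $1\le k\le n/8$, at least $k$ of them are edges with probability at least $16^{-k}/k!$.

So we can couple the two exposures in such a way that the children of $x$ can be embedded, unless there are more than $n/8$ of them. By Step~1, a.a.s.\ this process embeds the whole forest $R_0$.

\smallskip\noindent\emph{Step 4: completing the coupling.}
Choose $|S|$ of the star components from Step~1, and move them onto the stars from Step~2. Extend the resulting embedding of $R_0$ to a bijection $\psi\colon[n]\to V$. Then $S\subseteq\psi(B)$, and $\psi$ maps every arc of $R$ with tail in $B$ to an edge of $H$.

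Given $S$, the pair $(R,\psi)$ is independent of the sets $O_v$. We may therefore take $\psi^{-1}(O_{\psi(x)})$ as the fresh set chosen by $x\notin B$ in the definition of $O$. Then $\psi$ embeds $O$ into $H$. Since $O$ is a.a.s.\ $\cT(n,\Delta)$-universal, so is $H$.
\end{proof}

\section{Concluding remarks}

Alon, Krivelevich and Sudakov~\cite{AKS} conjectured that every regular graph with a large enough spectral gap, depending only on $\Delta$, is $\cT(n,\Delta)$-universal. This is known when the ratio of the degree to the second eigenvalue is at least polylogarithmic in $n$ \cite{HMMP}. Our method needs a random host graph, but it does settle the case of the uniformly random $d$-regular graph $G_{n,d}$.

\begin{cor}
For every $\Delta\ge2$ there is $d_0$ such that, for every fixed $d\ge d_0$, the graph $G_{n,d}$ (with $dn$ even) is a.a.s.\ $\cT(n,\Delta)$-universal.
\end{cor}

\begin{proof}
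Recall that two models are \emph{contiguous} if the same events hold a.a.s.\ in both. We use three known results, for fixed degrees.
\begin{itemize}
\item For $k\ge3$, a uniformly random simple $k$-regular bipartite graph is contiguous to a union of $k$ random disjoint perfect matchings~\cite{MRRW}.
\item For $k\ge2$, the union of $k$ random permutations, conditioned to be a simple graph, is contiguous to $G_{n,2k}$ \cite{GJKW}.
\item For $d',d''\ge3$, the union of $G_{n,d'}$ and $G_{n,d''}$, conditioned on their being edge-disjoint, is contiguous to $G_{n,d'+d''}$ \cite{Wor}.
\end{itemize}
All the conditioning events here have probability bounded away from zero. By the first result, we may replace each $\vec C(n,K-1)$ in Theorem~\ref{thm:tech} by $K-1$ disjoint random permutations. By the second, $G_{n,2\Delta K}$ is a.a.s.\ universal. By the third, we may take $d_0=2\Delta K+3$.
\end{proof}

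We have not determined the constant in the second order term of Theorem~\ref{thm:main}. Our value of $C$ grows with $\Delta$, whereas the lower bound suggests that $np=\log(1/\alpha)+\log\log(3/\alpha)+\omega(1)$ is enough. To prove this, one would have to use the vertices of small degree in $G(n,p)$ as leaves or as vertices of degree two, instead of supplying them with full stars.

\end{document}
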